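\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\theoremstyle{definition} \newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ddd}{\overrightarrow{\Delta}}
\newcommand{\pk}{\overrightarrow{p_k}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\nn}{\mathfrak{n}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}

\title{Gaussian bounds for the heat kernel on differential forms of covering manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a non-compact normal covering of a closed Riemannian manifold, with deck group $\Gamma$. Under the volume doubling property we give, in each degree $k$, a necessary and sufficient condition for the heat kernel on $k$-forms to satisfy a Gaussian upper bound. The condition involves no curvature: it is stated in terms of twisted cohomology and cup products. When it holds, the heat semigroup on $k$-forms is uniformly bounded on $L^p$ for all $p\in[1,\infty]$ and all invariant metrics. We then prove, with no assumption on the volume, a rigidity theorem of Cheeger--Gromoll type. If the heat kernels on forms of all degrees are dominated, up to constants, by the heat kernel on functions, then $\Gamma$ is virtually abelian. We determine all coverings with this property.
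\end{abstract}

\section{Introduction and main results}\label{sec1}

Let $M$ be a connected non-compact Riemannian manifold of dimension $n$ on which a discrete group $\Gamma$ acts freely, properly and isometrically, with compact quotient. We write $\rho$ for the distance, $\mu$ for the measure and $v(x,r)=\mu(B(x,r))$. By Gromov's theorem \cite{Gr}, the doubling property
\begin{equation}\tag{D}\label{D}
v(x,2r)\le C\,v(x,r),\qquad x\in M,\ r>0,
\end{equation}
holds if and only if $\Gamma$ has a torsion-free nilpotent subgroup of finite index. We call such a subgroup \emph{admissible}. In this case $v(x,r)\asymp r^D$ for $r\ge1$ and some integer $D$, and the heat kernel $p(t,x,y)$ on functions satisfies Gaussian upper and lower bounds (see \cite{SC}).

Let $\cD=d+d^*$. We denote by $\ddd_k$ the restriction of $\cD^2$ to $k$-forms and by $\pk(t,x,y)$ its heat kernel. We are interested in the estimate
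\begin{equation}\tag{$G_k$}\label{Gk}
|\pk(t,x,y)|\le \frac{C}{v(x,\sqrt t)}\exp\left(-c\frac{\rho^2(x,y)}{t}\right),\qquad t>0,\ x,y\in M.
\end{equation}

\medskip
\underline{Question}: For which coverings, and in which degrees, does \eqref{Gk} hold?
\medskip

This is the periodic case of a problem raised by Coulhon and Zhang \cite{CZ}: to decide when a Gaussian bound passes from functions to forms. The usual approach starts from Bochner's formula $\ddd_k=\nabla^*\nabla+R_k$ and treats the negative part $R_k^-$ as a perturbation. It leads to \eqref{Gk} when $R_k^-$ is strongly sub-critical and small at infinity, see Devyver \cite{De} and Coulhon, Devyver and Sikora \cite{CDS}. A non-zero periodic $R_k^-$ is not small at infinity. It is bounded, however, so under \eqref{D} the results of Magniez and Ouhabaz \cite{MO} apply. For large $t$ they give \eqref{Gk} with an additional power of $t$, and a bound for $\|e^{-t\ddd_k}\|_{p-p}$ by a power of $t\log t$.

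Our answer is topological. Let $\Gamma_0$ be admissible and put $M_0=M/\Gamma_0$. The group $\Gamma_0$ is a lattice in a simply connected nilpotent Lie group $N$. Let $\nn=\nn_1\supset\nn_2\supset\cdots$ be the lower central series of its Lie algebra, and let $G$ be the Carnot group with Lie algebra $\bigoplus_i\nn_i/\nn_{i+1}$. Take a basis $X_1,\dots,X_m$ of $\nn_1/\nn_2$, viewed as left-invariant vector fields on $G$. The dual basis $a_1,\dots,a_m$ is a basis of $\Hom(\Gamma_0,\R)\subset H^1(M_0;\R)$. For a unitary character $\chi$ of $\Gamma_0$, consider the operator
\[
\partial=\sum_{j=1}^m (a_j\cup\,\cdot\,)\,X_j
\]
on functions from $G$ to the finite-dimensional space $H^*(M_0;\chi)$. We shall see that $\partial^2=0$. If $(\sigma,\cK)$ is a unitary representation of $G$, with space of smooth vectors $\cK^\infty$, we let $X_j$ act through $\sigma$ and put
\[
\overline H^k(\chi,\sigma)=\frac{\{v\in H^k(M_0;\chi)\otimes\cK:\ \partial v=0\text{ weakly}\}}
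{\text{closure of }\partial\big(H^{k-1}(M_0;\chi)\otimes\cK^\infty\big)}.
\]
Finally, $\overline H^k(M_0;\pi)$ denotes the reduced cohomology of $M_0$ with coefficients in a unitary representation $\pi$ of $\Gamma_0$.

\begin{defi}
The covering satisfies $(H_k)$ if there are an admissible subgroup $\Gamma_0$ and a finite set $\Sigma$ of unitary characters of $\Gamma_0$ such that
\begin{enumerate}[(a)]
\item $\overline H^k(M_0;\pi)=0$ whenever no element of $\Sigma$ is a subrepresentation of $\pi$;
\item $\overline H^k(\chi,\sigma)=0$ whenever $\chi\in\Sigma$ and $\sigma$ has no non-zero fixed vector.
\end{enumerate}
\end{defi}

The metric does not appear in this definition. We can now state the first theorem.

\begin{thm}\label{thm1}
Assume \eqref{D} and let $0\le k\le n$. Then \eqref{Gk} holds if and only if $(H_k)$ holds.
\end{thm}

Heat kernels on forms of coverings have mostly been studied through the Novikov--Shubin invariants. Gromov and Shubin \cite{GS} proved that the decay of the heat trace is a homotopy invariant. Together with a theorem of Sikora \cite{Si}, this already shows that \eqref{Gk} does not depend on the invariant metric, but it does not say when \eqref{Gk} is true. The closest earlier results are those of Lott \cite{Lo} on abelian coverings and Heisenberg groups, and those of Rumin \cite{Ru2}, who estimated the decay on Carnot groups in terms of the weights of their cohomology. When $M$ is a Carnot group and $\chi=1$, the operator $\partial$ is the first order part of Rumin's differential. In Theorem \ref{thm1} the topology of $M$ is arbitrary, $N$ need not be graded, and nothing is assumed about weights.

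\begin{cor}
Assume \eqref{D} and $(H_k)$. Then $\sup_{t>0}\|e^{-t\ddd_k}\|_{p-p}<\infty$ for all $p\in[1,\infty]$, and the Riesz transform $\cD\ddd_k^{-1/2}$ is bounded on $L^p$ for $p\in(1,2]$. If $(H_k)$ holds for all $k$, these Riesz transforms are bounded for all $p\in(1,\infty)$.
\end{cor}

The first assertion follows by integrating \eqref{Gk}. The second one is a consequence of \eqref{D} and \eqref{Gk}, by \cite{Si}, and the last one follows by duality. So for these coverings the growth allowed by \cite{MO} does not occur. We do not claim that $(H_k)$ is necessary for uniform boundedness on $L^p$.

For the next result we drop assumption \eqref{D}. If $R_k\ge0$, then $|\pk|\le p$ by \cite{HSU}. If $R_1\ge0$, then $\Gamma$ is virtually abelian by the theorem of Cheeger and Gromoll \cite{CG}. We show that this conclusion survives when the domination holds only up to constants, provided that it holds in every degree.

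\begin{thm}\label{thm2}
The following assertions are equivalent.
\begin{enumerate}[(i)]
\item There are $C,c\ge1$ such that $|\pk(t,x,y)|\le C\,p(ct,x,y)$ for all $k$, $t$, $x$ and $y$.
\item Property \eqref{D} holds, and \eqref{Gk} holds for all $k$.
\item The group $\Gamma$ has a free abelian subgroup $\Gamma_0$ of finite index such that $H^*(M_0;\chi)=0$ for all but finitely many unitary characters $\chi$, and such that the sequence
\[
0\to H^0(M_0;\chi)\xrightarrow{a\cup}H^1(M_0;\chi)\xrightarrow{a\cup}\cdots\xrightarrow{a\cup}H^n(M_0;\chi)\to0
\]
is exact for every unitary character $\chi$ and every non-zero $a\in\Hom(\Gamma_0,\R)$.
\end{enumerate}
\end{thm}

Thus, if $\Gamma$ is a torsion-free non-abelian nilpotent group, then \eqref{Gk} fails in some degree, whatever the dimension, the topology and the metric of the base. If $M$ is orientable and $n=3$, the Hodge star shows that domination on $1$-forms alone forces $\Gamma$ to be virtually abelian.

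We end with some cases in which $(H_k)$ can be checked. The third one shows that no fixed number of low degrees is enough in Theorem \ref{thm2}. For Heisenberg groups and quadratically presented groups, the corresponding decay of the heat trace is known, see \cite{Lo,Ru2}.

\begin{prop}\label{prop1}
Let $M$ be the universal covering of a closed Riemannian manifold.
\begin{enumerate}[(i)]
\item If $M$ is contractible, the assertions of Theorem \ref{thm2} hold if and only if $\Gamma$ is virtually abelian.
\item Under \eqref{D}, the validity of $(G_1)$ depends only on $\Gamma$. It holds if $\nn$ has a presentation by homogeneous quadratic relations. It fails if two independent classes in $H^1(\Gamma_0;\R)$ have zero cup product.
\item If $M$ is contractible and $\Gamma$ is a lattice in the Heisenberg group of dimension $2q+1$, then \eqref{Gk} holds if and only if $k\notin\{q,q+1\}$.
\end{enumerate}
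\end{prop}

In Section \ref{sec2} we relate $\cD$, at large scales, to the operator $\partial+\partial^*$ on $G$. Section \ref{sec3} contains the proof of Theorem \ref{thm1}. Theorem \ref{thm2} and Proposition \ref{prop1} are proved in Section \ref{sec4}.

Forms are complex-valued unless a Hilbert space of coefficients is specified. The letters $C$ and $c$ stand for positive constants which may differ from one occurrence to the next.

\section{Preliminaries}\label{sec2}

In this section we assume \eqref{D}. We fix an admissible subgroup $\Gamma_0$, a word length $\ell$ on it, a bounded Borel fundamental domain $F$ for its action, and a point $o\in F$.

Choose subspaces $V_i$ with $\nn_i=V_i\oplus\nn_{i+1}$. Through the exponential maps, both $N$ and $G$ are identified with the vector space $\bigoplus V_i$. We write their products as $x\cdot y$ and $xy$, respectively. Let $\delta_r$ be multiplication by $r^i$ on $V_i$ and put $|x|=\sum\|x_i\|^{1/i}$. Lebesgue measure is a Haar measure for both groups, and $\delta_r$ is an automorphism of $G$ with Jacobian $r^D$. By the Campbell--Hausdorff formula,
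\begin{equation}\label{law}
\delta_{1/r}(\delta_rx\cdot\delta_ry)=xy+O(1/r)\qquad(r\to\infty),
\end{equation}
locally uniformly and with all derivatives. We also have $\ell(\gamma)\asymp|\gamma|$ on $\Gamma_0$, see \cite{Gu}.

Since $N$ is contractible, there is a smooth $\Gamma_0$-equivariant map $\Phi:M\to N$. The pull-back $\theta$ of the Maurer--Cartan form of $N$ is $\Gamma_0$-invariant, hence bounded. Its $V_1$-component is $\sum\alpha_jX_j$, where $\alpha_j$ is a closed $1$-form representing $a_j$. The $V_2$-component of the equation $d\theta+\frac12[\theta,\theta]=0$ shows that $\sum_{i<j}(a_i\cup a_j)\otimes[X_i,X_j]=0$, the bracket being that of $G$. This means that $\partial^2=0$.

By Hodge theory, $\overline H^k(M_0;\pi)$ is isomorphic to the space of $k$-forms $u$ on $M$, with values in the space of $\pi$, such that $\gamma^*u=\pi(\gamma)u$ and $\cD u=0$. For a character $\chi$ we denote this space by $E^k_\chi$, and we give $E_\chi=\bigoplus_kE^k_\chi$ the scalar product of $L^2(F)$. Let $e_j$ be the cup product by $a_j$ on $E_\chi$. The operator
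\[
L=\partial+\partial^*=\sum_j(e_j-e_j^*)X_j
\]
is formally self-adjoint. For any choice of scalar products on the spaces $E^k_\chi$,
\begin{equation}\label{harm}
\overline H^k(\chi,\sigma)\cong\{v\in E_\chi^k\otimes\cK:\ Lv=0\text{ weakly}\}.
\end{equation}
The last equation says that $g\mapsto\sigma(g)v$ is a distributional solution of $Lf=0$ on $G$.

Put $\Phi_r=\delta_{1/r}\circ\Phi$. If $f=\sum\phi_l\eta_l$ is a finite sum, where the $\phi_l$ are functions on $G$ and the $\eta_l$ are forms on $M$, we write $f_r=\sum(\phi_l\circ\Phi_r)\eta_l$. By \eqref{law},
\begin{equation}\label{cell}
\Phi_r(x)=\delta_{1/r}\gamma+O(1/r)\qquad\text{for }x\in\gamma F,
\end{equation}
as long as $\Phi_r(x)$ or $\delta_{1/r}\gamma$ stays bounded. If $f$ has compact support, $f_r$ is therefore supported in $B(o,Cr)$, where $C$ depends only on the support of $f$.

\begin{lem}\label{test}
There is $\kappa>0$ such that the following holds for all unitary characters $\chi,\chi'$.
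\begin{enumerate}[(i)]
\item Let $f\in C_c(G;E_\chi)$ and $h\in C(G;E_{\chi'})$. As $r\to\infty$, the quantity $r^{-D}\int_M\langle h_r,f_r\rangle$ tends to $\kappa\int_G\langle h,f\rangle$ if $\chi=\chi'$, and to $0$ otherwise.
\item For $f\in C^\infty_c(G;E_\chi)$ there are forms $J_rf$, linear in $f$, of the same degree as $f$ and supported in $\Phi_r^{-1}(\operatorname{supp}f)$, such that uniformly on $M$
\[
J_rf=f_r+O(r^{-1}),\qquad \cD J_rf=r^{-1}(Lf)_r+O(r^{-2}).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) We may take $f=\phi\eta$ and $h=\psi\eta'$. By \eqref{cell}, the quantity equals
\[
\Big(\int_F\langle\eta',\eta\rangle\Big)\,r^{-D}\sum_{\gamma}(\psi\bar\phi)(\delta_{1/r}\gamma)\,(\chi'\bar\chi)(\gamma)+o(1).
\]
If $\chi=\chi'$, this is a Riemann sum, and $1/\kappa$ is the covolume of $\Gamma_0$ in $N$. Otherwise choose $\gamma_0$ with $(\chi'\bar\chi)(\gamma_0)\ne1$. The substitution $\gamma\mapsto\gamma\gamma_0$ multiplies the expression by this number, up to $o(1)$. So it tends to $0$.

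(ii) By \eqref{law}, the derivative of $\phi\circ\delta_{1/r}$ along a left-invariant field of $N$ is $O(r^{-2})$ if the field belongs to $\nn_2$. For the field $X_j$ it is $r^{-1}(X_j\phi)\circ\delta_{1/r}+O(r^{-2})$. Hence
\[
\cD f_r=r^{-1}\sum_j\big((\alpha_j\wedge-\iota_{\alpha_j})X_jf\big)_r+O(r^{-2}).
\]
Let $\eta\in E_\chi^k$. Since $\alpha_j$ is closed, $\alpha_j\wedge\eta$ is closed and $\iota_{\alpha_j}\eta$ is coclosed. Hodge theory on $M_0$ gives
\[
\alpha_j\wedge\eta=e_j\eta+d\zeta,\qquad\iota_{\alpha_j}\eta=e_j^*\eta+d^*\zeta',
\]
with unique $\chi$-equivariant $k$-forms $\zeta$ and $\zeta'$, the first coexact and the second exact. Put $Z_j\eta=\zeta'-\zeta$. Then $\cD Z_j\eta=(e_j-e_j^*)\eta-(\alpha_j\wedge-\iota_{\alpha_j})\eta$, and we take $J_rf=f_r+r^{-1}\sum_j(Z_jX_jf)_r$.
\end{proof}

The forms $J_rf$ are the oscillating test functions of homogenization theory, used on groups of polynomial growth by Alexopoulos \cite{Al}. The next lemma is a device of Colding and Minicozzi \cite{CM}.

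\begin{lem}\label{pigeon}
Let $(Q_R)_{R\ge R_0}$ be a non-decreasing family of positive definite Hermitian forms on a space of dimension $2l$, with $Q_R\le CR^DQ_{R_0}$. Then for some $R\ge R_0$ we have $Q_{2R}\le4^{D+1}Q_R$ on a subspace of dimension $l$.
\end{lem}

\begin{proof}
Since $\det Q_R=O(R^{2lD})$, there is $R$ with $\det Q_{2R}\le2^{2l(D+1)}\det Q_R$. The eigenvalues of $Q_{2R}$ with respect to $Q_R$ are at least $1$. So at least $l$ of them are at most $4^{D+1}$.
\end{proof}

For a positive operator $A$ commuting with $\Gamma_0$ we put $\Tr_0A=\Tr(1_FA1_F)$. This is the von Neumann trace, and it satisfies $\Tr_0(S^*S)=\Tr_0(SS^*)$. Let $\Pi_\varepsilon$ be the spectral projection of $\ddd_k$ for the interval $[0,\varepsilon^2]$.

\begin{lem}\label{trace}
If $\Tr_0\Pi_\varepsilon\le C\varepsilon^D$ for all small $\varepsilon$, then \eqref{Gk} holds.
\end{lem}

\begin{proof}
Put $h_t(y)=\tr\pk(t,y,y)$. This function is invariant, and by the spectral theorem $\int_Fh_t=\Tr_0e^{-t\ddd_k}\le Ct^{-D/2}$ for $t\ge1$. We have $|\pk(t,y,z)|^2\le h_t(y)h_t(z)$. Since $R_k$ is bounded, we also have $|\pk|\le Cp$ for $t\le3$. The semigroup property gives, for $t\ge1$,
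\[
|\pk(t+2,x,x)|\le C\Big(\int_Mp(1,x,y)h_t(y)^{1/2}d\mu(y)\Big)^2\le C\int_Mp(1,x,y)h_t(y)\,d\mu(y)\le C\int_Fh_t.
\]
In the last step we used that $\sum_\gamma p(1,x,\gamma y)$, the heat kernel of $M_0$, is bounded. Hence $|\pk(t,x,x)|\le C/v(x,\sqrt t)$ for all $t>0$. Under \eqref{D}, this on-diagonal bound implies \eqref{Gk} by \cite[Theorems 1 and 4]{Si}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec3}

Property \eqref{D} is assumed in the whole section. We begin with the necessity of $(H_k)$.

\begin{prop}\label{nec}
Assume \eqref{Gk}. Then condition (b) holds for every admissible subgroup and every unitary character. Moreover, there is an admissible subgroup all of whose finite index subgroups satisfy condition (a) for some finite set $\Sigma$.
\end{prop}

\begin{proof}
\noindent\underline{Step 1}. Let $A,r\ge1$. Let $W$ be a space of Lipschitz $k$-forms supported in $B(o,Ar)$ and satisfying $\|\cD u\|_2\le Ar^{-1}\|u\|_2$. We claim that $\dim W$ is bounded by a constant which depends on $A$ but not on $r$.

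Let $u_1,\dots,u_l\in W$ be orthonormal. Jensen's inequality for the spectral measure gives $(e^{-r^2\ddd_k}u_i,u_i)\ge e^{-A^2}$. Therefore
\[
l\,e^{-A^2}\le\int_{B(o,Ar)}\tr\pk(r^2,x,x)\,d\mu(x)\le CA^D.
\]

\noindent\underline{Step 2}. Let $\cB_0$ be the space of bounded $k$-forms $h$ with $\cD h=0$. Suppose that it has a subspace of dimension $2l$. We apply Lemma \ref{pigeon} to $Q_R(h)=\int_{B(o,R)}|h|^2$, with $R_0\ge1$ large. Let $\phi$ be a $(2/R)$-Lipschitz function, equal to $1$ on $B(o,R)$ and supported in $B(o,2R)$. On a subspace of dimension $l$ we get
\[
\|\cD(\phi h)\|_2^2\le4R^{-2}Q_{2R}(h)\le4^{D+2}R^{-2}\|\phi h\|_2^2.
\]
Step 1 bounds $l$. So $\cB_0$ is finite-dimensional.

An admissible subgroup acts on $\cB_0$ and preserves the supremum norm. The closure of its image in $GL(\cB_0)$ is a compact nilpotent Lie group, whose identity component is a torus. Let $\Gamma_0$ be any finite index subgroup which is mapped into this torus. Then $\cB_0$ has a basis $(\eta_i)$ with $\gamma^*\eta_i=\chi_i(\gamma)\eta_i$, and we take $\Sigma=\{\chi_i\}$. Let $u$ be a $\pi$-equivariant $k$-form with $\cD u=0$. Its scalar components belong to $\cB_0$, so $u=\sum\eta_i\otimes v_i$. Equivariance gives $\pi(\gamma)v_i=\chi_i(\gamma)v_i$. This proves (a).

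\medskip
\noindent\underline{Step 3}. Let $\Gamma_0$ and $\chi$ be arbitrary, and let $\mathcal Y$ be the space of bounded smooth solutions $f:G\to E^k_\chi$ of $Lf=0$. It is invariant under dilations. Suppose that it has a subspace of dimension $2l$. Lemma \ref{pigeon}, followed by a dilation, gives a subspace of dimension $l$ on which
\[
\int_{|g|\le2}|f|^2\le4^{D+1}\int_{|g|\le1}|f|^2
\]
and on which the right-hand side is positive definite. Fix a smooth function $\psi$, equal to $1$ on $\{|g|\le1\}$ and supported in $\{|g|\le2\}$. By Lemma \ref{test}, as $r\to\infty$,
\[
r^{-D}\|J_r(\psi f)\|_2^2\to\kappa\int_G|\psi f|^2,\qquad
r^{2-D}\|\cD J_r(\psi f)\|_2^2\to\kappa\int_G|L(\psi f)|^2\le C\int_{|g|\le2}|f|^2.
\]
For large $r$, Step 1 applies to the forms $J_r(\psi f)$ with a constant $A$ independent of $l$. So $\mathcal Y$ is finite-dimensional.

Let $f\in\mathcal Y$. The functions $(f-f(0))\circ\delta_s$ belong to $\mathcal Y$ and tend to $0$ pointwise as $s\to0$. As $\mathcal Y$ is finite-dimensional, they tend to $0$ uniformly. But their supremum norm does not depend on $s$, so $f$ is constant. Now let $v$ be as in \eqref{harm}. For $w\in\cK^\infty$, the function $g\mapsto(\sigma(g)v,w)_\cK$ belongs to $\mathcal Y$. Hence $v$ is fixed by $\sigma$, which proves (b).
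\end{proof}

From now on we assume $(H_k)$. Let $\cB=\bigoplus_{\chi\in\Sigma}E^k_\chi$. This is a finite-dimensional space of forms on $M$, which we norm as an orthogonal sum. Fix a ball $B\supset F$ so large that restriction to $B$ is injective on $\cB$.

Let $(\pi,\cK)$ be a unitary representation of $\Gamma_0$. The group acts on $\cK$-valued forms by $T_\gamma u=\pi(\gamma)(\gamma^{-1})^*u$. On $E^k_\chi\otimes\cK$ this action is $1\otimes\bar\chi\pi$, so it is unitary on $\cB\otimes\cK$. Split $\cK$ into the eigenspaces of the characters in $\Sigma$ and their orthogonal complement. Condition (a) then shows that, for $k$-forms,
\begin{equation}\label{liou}
T_\gamma u=u\text{ for all }\gamma\ \text{ and }\ \cD u=0\quad\Longrightarrow\quad u\in\cB\otimes\cK.
\end{equation}

Let $u$ be a $T$-invariant $k$-form, and let $\beta$ be its orthogonal projection on $\cB\otimes\cK$ for the scalar product of $L^2(B)$. We put
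\[
w=u-\beta,\qquad b(\gamma)=w-T_\gamma w=T_\gamma\beta-\beta,\qquad
\Theta(r)=\|w\|_{L^2(B)}+\max_{\ell(\gamma)\le r}\|b(\gamma)\|.
\]
Note that $w$ is defined on all of $M$, that $b(\gamma)\in\cB\otimes\cK$, and that
\begin{equation}\label{cocycle}
b(\gamma\gamma')=b(\gamma)+T_\gamma b(\gamma'),\qquad\|w-b(\gamma)\|_{L^2(\gamma F)}=\|w\|_{L^2(F)}.
\end{equation}

The following estimate is the main point. It says that a form of frequency $\varepsilon$ stays close to an element of $\cB\otimes\cK$ up to distances of order $1/\varepsilon$.

\begin{prop}\label{holder}
There is a constant $C$, independent of $\pi$, such that if $\|u\|_{L^2(F)}=1$ and $\|\cD u\|_{L^2(F)}\le\varepsilon$, then $\Theta(r)\le C(\varepsilon r)^{1/2}$ for all integers $r\ge1$.
\end{prop}

\begin{proof}
We argue by compactness, as Avellaneda and Lin \cite{AL} do in homogenization, and we select the worst scale as in Simon \cite{Sim}. The use of central elements comes from the cohomology theory of unitary representations, see \cite{Sh}.

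\medskip
\noindent\underline{Step 1}. Clearly $\Theta\le C_0$ for a constant $C_0$. Suppose that the statement is false. Then there are $(\pi_j,\cK_j)$, $u_j$ and $\varepsilon_j>0$ such that
\[
A_j:=\max_{r\ge1}\frac{\Theta_j(r)}{(\varepsilon_jr)^{1/2}}\longrightarrow\infty.
\]
Let $r_j$ be an integer at which the maximum is attained. We have
\[
\frac{\varepsilon_j}{\Theta_j(r_j)}=\frac{\Theta_j(r_j)}{A_j^2r_j}\le\frac{C_0}{A_j^2r_j}.
\]
We divide $u_j$ by $\Theta_j(r_j)$. After this normalization $\Theta_j(r_j)=1$, and uniformly in $\gamma$
\begin{equation}\label{norm}
\|w_j\|_{L^2(B)}\le r_j^{-1/2},\qquad
\|b_j(\gamma)\|\le\big(\ell(\gamma)/r_j\big)^{1/2},\qquad
\|\cD w_j\|_{L^2(\gamma F)}=o(1/r_j).
\end{equation}
Passing to a subsequence, we may assume that $r_j$ is constant or tends to infinity. From now on, limits are taken along a free ultrafilter. Let $(\pi,\cK)$ be the ultraproduct of the representations $(\pi_j,\cK_j)$. By the limit of a bounded sequence of vectors in $\cK_j$ we mean its class in $\cK$.

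\medskip
\noindent\underline{Step 2}. Suppose that $r_j=r$ is constant. By \eqref{cocycle}, \eqref{norm} and ellipticity of $\cD$, the forms $w_j$ are bounded in $H^1$ on every ball. Define a $\cK$-valued form $w\in L^2_{loc}$ by $(w,\phi)=\lim(w_j,\phi)$ for scalar $L^2$ forms $\phi$ with compact support. By Rellich's theorem, the expansions of the $w_j$ in a fixed orthonormal basis of scalar forms in $L^2(B)$ have uniformly small tails. Hence $\|w_j\|_{L^2(B)}\to\|w\|_{L^2(B)}$. It follows that $\cD w=0$, that $w$ is orthogonal to $\cB\otimes\cK$ in $L^2(B)$, and that
\[
b(\gamma):=w-T_\gamma w\in\cB\otimes\cK,\qquad\|b(\gamma)\|\le\ell(\gamma)^{1/2}.
\]
Moreover $\|w\|_{L^2(B)}+\max_{\ell(\gamma)\le r}\|b(\gamma)\|=1$, so $w\ne0$. We shall prove that $w=0$.

We first make an observation. Let $\cK'$ be a closed invariant subspace of $\cK$, and let $w'$ and $b'$ be the components of $w$ and $b$ in it. Suppose that $b'$ is a coboundary, that is, $b'(\gamma)=\beta'-T_\gamma\beta'$ with $\beta'\in\cB\otimes\cK'$. Then \eqref{liou} applies to $w'-\beta'$. Thus $w'\in\cB\otimes\cK'$, and $w'=0$ by orthogonality. In this situation we may replace $\cK$ by the orthogonal complement of $\cK'$.

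Let $\Gamma_0=\Gamma^{(1)}\supset\Gamma^{(2)}\supset\cdots$ be the lower central series. Assume that $\pi=1$ and $b=0$ on $\Gamma^{(i+1)}$, which is true for large $i$. Let $z\in\Gamma^{(i)}$. Then $\pi(z)$ commutes with $\pi(\Gamma_0)$. Also $b(z\gamma)=b(\gamma z)$, that is,
\begin{equation}\label{central}
(1-T_z)b(\gamma)=(1-T_\gamma)b(z).
\end{equation}
Let $\cK'$ be the spectral subspace of $\pi(z)$ for a closed arc which contains none of the numbers $\chi(z)$, $\chi\in\Sigma$. On $\cB\otimes\cK'$, the operator $1-T_z$ is invertible and commutes with $T$. So $b'$ is a coboundary by \eqref{central}. By the observation, we may assume that for every $z\in\Gamma^{(i)}$ the spectrum of $\pi(z)$ is contained in $\{\chi(z):\chi\in\Sigma\}$.

If $i\ge2$, then $\chi(z)=1$. Hence $\pi(z)=1$ and $b(z^l)=l\,b(z)$. The growth bound on $b$ gives $b(z)=0$, and the induction continues.

When we reach $i=1$, the group $\pi(\Gamma_0)$ is generated by finitely many commuting unitary operators with finite spectrum. So $\cB\otimes\cK$ is a finite orthogonal sum of subspaces on each of which $T$ is a character. If this character is non-trivial, the corresponding component of $b$ is a coboundary by \eqref{central}. If it is trivial, the component is a homomorphism of sublinear growth, hence zero. Thus $b$ is a coboundary and $w=0$, a contradiction.

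\medskip
\noindent\underline{Step 3}. Suppose now that $r_j\to\infty$. For $g\in G$, choose $\gamma_j\in\Gamma_0$ with $\delta_{1/r_j}\gamma_j\to g$, and put
\[
b(g)=\lim b_j(\gamma_j)\in\cB\otimes\cK.
\]
By \eqref{law}, \eqref{cocycle} and \eqref{norm}, this does not depend on the choice of $(\gamma_j)$, and
\begin{equation}\label{hold}
b(0)=0,\qquad\|b(g)-b(h)\|\le C|h^{-1}g|^{1/2}.
\end{equation}
Since $\max_{\ell(\gamma)\le r_j}\|b_j(\gamma)\|\to1$, the function $b$ is not zero. Fix $\chi\in\Sigma$ such that the component $b^\chi$ of $b$ in $E^k_\chi\otimes\cK$ is not zero.

We claim that $Lb^\chi=0$ in the sense of distributions. Let $f\in C_c^\infty(G;E_\chi)$. The form $J_{r_j}f$ is supported in $O(r_j^D)$ sets $\gamma F$, with $\ell(\gamma)\le Cr_j$. On each of them $\|w_j\|_{L^2(\gamma F)}\le C$. By \eqref{norm},
\[
(w_j,\cD J_{r_j}f)=(\cD w_j,J_{r_j}f)=o(r_j^{D-1})\quad\text{in }\cK_j.
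\]
Lemma \ref{test} (ii) then gives
\begin{equation}\label{weak}
r_j^{-D}\big(w_j,(Lf)_{r_j}\big)\longrightarrow0.
\end{equation}
Let $\tau>0$. Take a finite partition of unity $(\psi_i)$ on the support of $f$, points $g_i\in\operatorname{supp}\psi_i$, and elements $\gamma_{i,j}$ with $\delta_{1/r_j}\gamma_{i,j}\to g_i$. If the supports are small enough and $j$ is large, \eqref{cell}, \eqref{cocycle} and \eqref{norm} show that
\[
\|w_j-b_j(\gamma_{i,j})\|_{L^2(\gamma F)}\le\tau
\]
whenever $\gamma F$ meets the support of $\psi_i\circ\Phi_{r_j}$. By Lemma \ref{test} (i), the limit in \eqref{weak} is therefore
\[
\kappa\sum_i\int_G\psi_i\,\langle b^\chi(g_i),Lf\rangle+O(\tau).
\]
We let $\tau$ and the size of the supports tend to $0$, and obtain $\int_G\langle b^\chi,Lf\rangle=0$. This proves the claim.

\medskip
\noindent\underline{Step 4}. Write $b^\chi=\sum\eta_i\otimes b^i$, where $(\eta_i)$ is a basis of $E^k_\chi$. Let $\cK_0$ be the closed span of all the vectors $b^i(h)$, $h\in G$. If $\delta_{1/r_j}\gamma_j\to g$, the operators $\bar\chi(\gamma_j)\pi_j(\gamma_j)$ define a unitary operator on $\cK$. By \eqref{cocycle}, it maps $b^i(h)$ to $b^i(gh)-b^i(g)$. Its restriction $\sigma(g)$ to $\cK_0$ thus depends only on $g$. In this way we obtain a unitary representation $\sigma$ of $G$, which is strongly continuous by \eqref{hold}, and
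\[
b^\chi(gh)=b^\chi(g)+\sigma(g)b^\chi(h).
\]

Let $G^{(i)}$ be the lower central series of $G$. Assume that $b^\chi=0$ on $G^{(i+1)}$, and let $z\in G^{(i)}$. Then
\[
\sigma(g)b^\chi(z)=b^\chi(gz)-b^\chi(g)=b^\chi(zg)-b^\chi(g).
\]
Since $L$ is left-invariant, Step 3 shows that this function of $g$ is annihilated by $L$. By \eqref{harm} and condition (b), the component of $b^\chi(z)$ orthogonal to the fixed vectors of $\sigma$ is zero. Hence $b^\chi(z^l)=l\,b^\chi(z)$. As $|z^l|\le l|z|$, estimate \eqref{hold} gives $b^\chi(z)=0$. By descending induction $b^\chi=0$ on $G$, a contradiction.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm1}]
We take for $\pi$ the left regular representation. The map $\omega\mapsto\sum_\gamma\gamma^*\omega\otimes\delta_{\gamma^{-1}}$ identifies the $L^2$ forms on $M$ with the $T$-invariant forms, and hence with $L^2(F)\otimes\ell^2(\Gamma_0)$. It commutes with $\cD$.

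Let $Su$ be the restriction to $F$ of the mean of $T_\gamma\beta$ over $\{\ell(\gamma)\le r\}$. Then $\|u-Su\|_{L^2(F)}\le C\Theta(r)$. Let $r$ be the integer part of $c/\varepsilon$, with $c$ small and $\varepsilon\le c$. By Proposition \ref{holder}, $\|Su\|\ge\frac12\|u\|$ on the range of $\Pi_\varepsilon$.

The ball $B$ meets finitely many translates of $F$. So the map $u|_F\mapsto\beta$ is a fixed finite sum of operators $P_h\otimes\pi(h)$, where $P_h:L^2(F)\to\cB$ is bounded. It follows that $S=\sum S_\gamma\otimes\pi(\gamma)$, with $O(r^D)$ non-zero terms, and each $S_\gamma$ has Hilbert--Schmidt norm $O(r^{-D})$. In particular $S$ commutes with the deck transformations, and
\[
\Tr_0\Pi_\varepsilon\le4\Tr_0(\Pi_\varepsilon S^*S\Pi_\varepsilon)\le4\Tr_0(S^*S)=4\sum_\gamma\|S_\gamma\|_{HS}^2\le Cr^{-D}\le C\varepsilon^D.
\]
Lemma \ref{trace} gives \eqref{Gk}. The converse is Proposition \ref{nec}.
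\end{proof}

\noindent{\bf Examples}. 1. Let $M=\R^n$ with any $\Z^n$-periodic metric. Then \eqref{Gk} holds for all $k$, by Proposition \ref{prop1} (i). Yet $R_1^-$ is strongly sub-critical in the sense of \cite{MO} only if the metric is flat. Indeed, sub-criticality gives $\|\nabla\omega\|_2\le C\|\cD\omega\|_2$. Taking $\omega=(\phi\eta)_r$ and letting $r\to\infty$, we see that every harmonic $1$-form $\eta$ on the torus is parallel.

2. Let $M$ be the universal covering of $\mathbb T^4\sharp\,\mathbb{CP}^2$. Then $(G_1)$ holds. Since $H^2(M_0;\chi)\ne0$ for every $\chi$, condition (a) fails for $k=2$, and so does $(G_2)$.

3. Let $M$ be an infinite cyclic covering of a three-dimensional Heisenberg nilmanifold $M_0$. The space $H^1(M_0;\R)$ has dimension $2$ and the cup product vanishes on it. So (b) fails for $k=1$, and $(G_1)$ fails although $\Gamma=\Z$.

\section{Proof of Theorem \ref{thm2}}\label{sec4}

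We first show that domination on $1$-forms controls the volume growth.

\begin{lem}\label{growth}
If $|\overrightarrow{p_1}(t,x,y)|\le C\,p(ct,x,y)$ for some $C,c\ge1$ and all $t,x,y$, then \eqref{D} holds.
\end{lem}

\begin{proof}
Let $F$ be a fundamental domain for $\Gamma$ and put $\tau_k(t)=\int_F\tr\pk(t,x,x)\,d\mu(x)$. If $\Gamma$ is not virtually nilpotent, then $\tau_0(t)=O(t^{-a})$ for every $a$, by theorems of Gromov and Varopoulos (see \cite{SC} or \cite[Theorem 1.2]{Ru2}). It is therefore enough to bound $\tau_0$ from below by a power of $t$.

Suppose that $c>1$. The isometry $d\Delta^{-1/2}$ commutes with $\Gamma$ and intertwines the Laplacians on functions and on $1$-forms. Hence $\tau_0(t)\le\tau_1(t)\le nC\tau_0(ct)$, and we conclude by iteration.

Suppose that $c=1$, and write $P_t=e^{-t\Delta}$. We have $|dP_tf|^2\le C^2P_s|dP_{t-s}f|^2$ for real $f\in C_c^\infty(M)$ and $0<s<t$. The usual Bakry--\'Emery interpolation gives
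\[
P_t(f^2)-(P_tf)^2=2\int_0^tP_s|dP_{t-s}f|^2ds\ge\frac{2t}{C^2}|dP_tf|^2.
\]
We apply duality in $L^2(p(t,x,y)d\mu(y))$ in each of $n$ orthonormal directions at $x$, and obtain
\[
\int_M\frac{|d_xp(t,x,y)|^2}{p(t,x,y)}\,d\mu(y)\le\frac{nC^2}{2t}.
\]
Let $h(t)=-\mu(F)^{-1}\int_F\int_Mp\log p\;d\mu(y)\,d\mu(x)$. The Li--Yau estimates on compact time intervals justify differentiation and integration by parts, since $M$ has bounded geometry. A non-negative $\Gamma$-invariant function of $(x,y)$ has the same integral over $F\times M$ and over $M\times F$. By the symmetry of $p$,
\[
h'(t)=\frac1{\mu(F)}\int_F\int_M\frac{|d_yp|^2}{p}=\frac1{\mu(F)}\int_F\int_M\frac{|d_xp|^2}{p}\le\frac{nC^2}{2t}.
\]
By Jensen's inequality, $\tau_0(2t)=\int_F\int_Mp^2\ge\mu(F)e^{-h(t)}\ge c't^{-nC^2/2}$ for $t\ge1$.
\end{proof}

The rigidity comes from the next lemma. For the planar Dirac operator in a constant magnetic field, it is the familiar existence of the zero Landau level. In the same spirit, Hasselmann \cite{Ha} proved that horizontal Dirac operators on Carnot manifolds are not hypoelliptic. We need a statement which does not use the Clifford relations, since the operators $e_j-e_j^*$ need not satisfy them.

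\begin{lem}\label{weyl}
Let $E\ne\{0\}$ be a finite-dimensional Hilbert space and let $q\ge1$. Let $A$ be a real-linear map from $\R^{2q}$ to the Hermitian operators on $E$, such that $A(y,\xi)$ is invertible for $(y,\xi)\ne0$. Then the operator $A(y,-i\partial_y)$ has a non-zero kernel in the Schwartz space $\mathcal S(\R^q;E)$.
\end{lem}

\begin{proof}
The operator is formally self-adjoint and globally elliptic in the sense of Shubin. If it is injective on $\mathcal S$, then it is invertible, and its inverse is a pseudo-differential operator with a smooth Weyl symbol $Q$ (see \cite[\S25]{Shu}; the proofs are the same for matrix symbols). Since $A$ is linear, the composition formula for Weyl symbols has only two terms:
\[
AQ+\frac1{2i}\{A,Q\}=I,\qquad QA+\frac1{2i}\{Q,A\}=I,
\]
where $\{A,Q\}=\sum_j(\partial_{\xi_j}A\,\partial_{y_j}Q-\partial_{y_j}A\,\partial_{\xi_j}Q)$. We evaluate these identities at the origin, where $A=0$, add them and take the trace. Since $\tr\{A,Q\}=-\tr\{Q,A\}$, we get $0=2\dim E$. This is absurd.
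\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Lemma \ref{growth}, assertion (i) implies \eqref{D}. Under \eqref{D}, the kernel $p$ has Gaussian upper and lower bounds. So (i) and (ii) are equivalent.

Assume (ii). By Proposition \ref{nec}, there is an admissible subgroup $\Gamma_0$ for which (a) holds in every degree, and (b) holds in every degree for every character. Let $E=H^*(M_0;\mathbb C)$, which corresponds to $\chi=1$. It is non-zero. Let $\sigma$ be a representation of $G$ without non-zero fixed vectors, and let $v\in E\otimes\cK^\infty$ satisfy $Lv=0$. Since $\partial^2=0$, the vectors $\partial v$ and $\partial^*v$ are orthogonal, so both vanish. The same is then true for each homogeneous component of $v$. By (b), $v=0$. Thus $L$ is injective on $E\otimes\cK^\infty$. Applied to the characters of $G$, this shows that
\begin{equation}\label{ell}
i\sum_j\xi_j(e_j-e_j^*)\ \text{ is invertible on $E$ for all }\xi\in\R^m\setminus\{0\}.
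\end{equation}

Suppose that $\Gamma_0$ is not abelian. Then there is a non-zero linear form $\lambda$ on $V_2$, and $\lambda([X,Y])$ is a skew-symmetric form on $V_1$ of rank $2q>0$. The operator $L$ does not depend on the basis $(X_j)$. We choose it so that $\lambda([X_j,X_{q+j}])=1$ for $j\le q$, and so that the form vanishes on all other pairs. Then $G$ has a Schr\"odinger representation on $L^2(\R^q)$ in which
\[
X_j\mapsto\partial_{y_j},\quad X_{q+j}\mapsto iy_j\quad(j\le q),\qquad X_j\mapsto0\quad(j>2q).
\]
It has no non-zero fixed vector. By \eqref{ell}, the image of $L$ in this representation satisfies the assumptions of Lemma \ref{weyl}. So $L$ is not injective on smooth vectors, a contradiction.

Hence $\Gamma_0$ is free abelian and $G=\R^m$. For a non-trivial character $\sigma$ of $G$, the operator $\partial$ is the cup product by $ia$, where $a\in\Hom(\Gamma_0,\R)$ is non-zero. So conditions (a) and (b), applied to characters, give (iii).

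Conversely, assume (iii). Then \eqref{D} holds. Let $\Sigma$ be the set of unitary characters with non-zero cohomology. A unitary representation of $\Gamma_0$ or of $G=\R^m$ is a direct sum of direct integrals of characters, and the kernels of $\cD$ and $L$ decompose accordingly. The spectral measure of a representation $\pi$ as in (a) does not charge $\Sigma$. That of a representation $\sigma$ as in (b) does not charge the trivial character. In both cases almost every fibre has zero kernel. So $(H_k)$ holds for all $k$, and Theorem \ref{thm1} gives (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop1}]
(i) If $\Gamma_0=\Z^m$, then $M_0$ is homotopy equivalent to a torus. Its cohomology vanishes for $\chi\ne1$ and is an exterior algebra for $\chi=1$. So assertion (iii) of Theorem \ref{thm2} holds. The converse is part of that theorem.

For the other two assertions we use two facts. First, the reduced cohomology of a finitely generated nilpotent group vanishes for every unitary representation without non-zero fixed vectors \cite[Theorem 4.1.3]{Sh}. So (a) holds with $\Sigma=\{1\}$ if $k=1$, and also for all $k$ if $M$ is contractible. By Theorem \ref{thm1} and Proposition \ref{nec}, \eqref{Gk} is then equivalent to (b) for $\chi=1$.

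Second, (b) holds if, for some choice of scalar products, every continuous solution $f:G\to E_1^k$ of $Lf=0$ is smooth. Indeed, the closed graph theorem then gives $|X_jf(0)|\le C\|f\|_\infty$ for bounded continuous solutions. By translation and dilation, these solutions are constant, and we conclude as in Proposition \ref{nec}.

(ii) We have $H^1(M_0)=H^1(\Gamma_0)$, and $H^2(\Gamma_0)\to H^2(M_0)$ is injective. So (b), for $k=1$ and $\chi=1$, depends only on $\Gamma_0$. If $a$ and $a'$ are independent and $a\cup a'=0$, then $a'$ gives a non-zero class for the character of $G$ defined by $a$. Thus (b) fails.

Suppose now that $\nn$ is generated by $V_1$ with a space of relations $R\subset\Lambda^2V_1$. Then $G\cong N$. By Nomizu's isomorphism $H^*(\Gamma_0;\R)\cong H^*(\nn)$ (see \cite{No}), the kernel of the cup product on $\Lambda^2V_1^*$ is the annihilator of $R$. Let $f=\sum f_ja_j$ satisfy $Lf=0$. The assignment $X_j\mapsto f_j$ defines a $1$-cocycle of the free Lie algebra with values in the distributions on $G$. The equation $\partial f=0$ says that this cocycle vanishes on $R$. It therefore descends to $\nn$ and defines a closed $1$-form on $G$. Hence $f_j=X_ju$ for a distribution $u$. If we declare the $a_j$ orthonormal, the equation $\partial^*f=0$ becomes $\sum X_j^2u=0$. By H\"ormander's theorem, $f$ is smooth.

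(iii) Here $n=2q+1$. Let $\Omega\in\Lambda^2V_1^*$ be the symplectic form. For $j\le q$ we have $H^j(M_0;\R)=\Lambda^jV_1^*/(\Omega\wedge\Lambda^{j-2}V_1^*)$. Between these degrees, $\partial$ is the differential of Rumin's contact complex. For $k\le q-1$, the system $\partial f=\partial^*f=0$ is hypoelliptic by \cite{Ru1}. So \eqref{Gk} holds for $k\le q-1$, and for $k\ge q+2$ by the Hodge star. By Theorem \ref{thm2} it fails in some degree. Since the Hodge star exchanges the degrees $q$ and $q+1$, it fails in both.
\end{proof}

\end{document}
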